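\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Hecke eigenvalues at primes and at shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be holomorphic Hecke cusp forms for $SL(2,\mathbb Z)$, and fix an integer $h\neq0$. We show that the shifted convolution of their Hecke eigenvalues has cancellation over the primes. In particular
$$
\sum_{p\le X}\lambda_f(p)\lambda_g(p+h)\ll X(\log X)^{-2.15}.
$$
We also prove that $\sum_{p\le X}\lambda_g(p+h)\ll X^{1-25/512+\varepsilon}$, where Pitt had the saving $1/392$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ and $g$ be holomorphic Hecke cusp forms for $SL(2,\mathbb Z)$, possibly equal, with normalized eigenvalues $\lambda_f(n)$ and $\lambda_g(n)$. We take these to be zero for $n\le0$. Fix an integer $h\ne0$. The sum of $\lambda_f(n)\lambda_g(n+h)$ over all $n\le X$ has been studied since Selberg \cite{S}. Here we restrict $n$ to the primes.

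Two neighbouring problems have been solved. Without the factor $\lambda_f(p)$ one has the cuspidal Titchmarsh problem. For this Pitt \cite{P} obtained the bound $X^{1-1/392+\varepsilon}$ when $h=-1$, and Assing, Blomer and Li \cite{ABL} obtained a power saving uniformly in $h$. With the divisor function $\tau$ in place of $\lambda_g$, one can open $\tau(p+h)$ and use a Bombieri--Vinogradov theorem for $f$, as Jiang and L\"u \cite{JL} do. That step is not available for a cusp form. There are also results on average over the shift \cite{KN}. The recent work on two-point correlations and on multiplicative functions at shifted primes (\cite{O}, \cite{LWW}, \cite{Li}, \cite{TC}) gives logarithmic savings in great generality. To our knowledge it does not treat a cuspidal weight on the prime itself, and the problem with two cusp forms and a fixed shift has remained open.

\begin{theorem}\label{t1}
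For $X\ge16$ we have
$$
\sum_{p\le X}\lambda_f(p)\lambda_g(p+h)\ll_{f,g,h}\frac{X\log\log X}{(\log X)^3}\prod_{p\le X}\left(1+\frac{|\lambda_g(p)|}{p}\right).
$$
\end{theorem}

The sieve bound for the sum of the absolute values (Lemma~\ref{nt}) is larger by the factor $\log X/\log\log X$. By the Sato--Tate theorem \cite{BGHT} the product is $(\log X)^{8/(3\pi)+o(1)}$, and this gives the bound in the abstract. The same method improves Pitt's exponent.

\begin{theorem}\label{t2}
We have
$$
\sum_{p\le X}\lambda_g(p+h)\ll_{g,h,\varepsilon}X^{1-\frac{25}{512}+\varepsilon}.
$$
The same bound holds for $\sum_{n\le X}\mu(n)\lambda_g(n+h)$, and for $\sum_{n\le X}\tau_k(n)\lambda_g(n+h)$ with any fixed $k$.
\end{theorem}

We write the linear and bilinear sums as Fourier coefficients of bounded functions on a congruence quotient. The coefficients of the linear equation go into the level, so only moduli divisible by them occur. Cauchy's inequality and Weil's bound then give an estimate of the strength of \cite[Theorem~1.4]{P}, but with logarithms in place of $X^\varepsilon$. This brings us within a power of $\log X$ of the exponents $1/2$ and $1/3$ in the sieve of Duke, Friedlander and Iwaniec \cite{DFI}, which we adapt to prove Theorem~\ref{t1}. We do not pass these exponents, and so we get no power saving there.

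For Theorem~\ref{t2} we combine the Kim--Sarnak bound with a density estimate for exceptional eigenvalues, as in \cite{T2}. Terms with three long smooth variables were handled in \cite{P} and \cite{ABL} through correlations with $\tau_3$ (see also \cite{M}). We put the shortest of the three into the level and apply the Kuznetsov formula, an idea taken from Topacogullari \cite{T1}.

\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$, $L=\log X$ and $\theta=7/64$, and we take $X$ large. Implied constants may depend on $f,g,h,\varepsilon$. The least and greatest prime factors of $n$ are $P^-(n)$ and $P^+(n)$. We use Deligne's bound $|\lambda_f(n)|,|\lambda_g(n)|\le\tau(n)$ freely. Let $\kappa$ be the weight of $g$. Fix a real smooth function $U_0$ supported in $[1/8,8]$ and equal to $1$ on $[1/4,4]$.

Detecting a congruence by additive characters and applying the Voronoi formula \cite[Chapter~4]{IK} gives the following.

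\begin{lemma}\label{vor}
For $c\ge1$ and $w\in C_c^\infty(0,\infty)$,
$$
\sum_{n\equiv h\,(c)}\lambda_g(n)w(n)=\frac{2\pi i^\kappa}{c}\sum_{d|c}\frac1d\sum_{k\ge1}\lambda_g(k)S(h,k;d)\int_0^\infty w(x)J_{\kappa-1}\Bigl(\frac{4\pi\sqrt{kx}}d\Bigr)dx.
$$
\end{lemma}

Let $G=SL(2,\mathbb R)$, with the usual coordinates $n(x)a(y)k(t)$ in which $n(x)a(y)i=x+iy$. Derivatives of functions on $G$ are right Lie derivatives in a fixed basis. The next lemma comes from the Kirillov model and the Sobolev inequality for cusp forms \cite[Section~2]{BH}.

\begin{lemma}\label{kir}
Let $Z\ge1$, and let $W$ be smooth and supported in $[1/8,8]$, with $W^{(j)}\ll_jZ^j$. There is a smooth function $\phi_{f,W}$ on $SL(2,\mathbb Z)\backslash G$ with
$$
\phi_{f,W}(n(x)a(y))=y^{1/2}\sum_{n\ge1}\lambda_f(n)W(ny)e(nx),
$$
whose derivatives of order $j\ge0$ are uniformly $O_j(Z^{B_j})$ for some constants $B_j$.
\end{lemma}

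For $d|q$ let $\Gamma=\Gamma_{q,d}$ be the group of matrices in $\Gamma_0(q)$ whose upper left entry is $\pm1$ modulo $d$. Its covolume is $O(dq\tau(q))$. The cusp $\infty$ has width one, the attached moduli are the multiples $c$ of $q$, and the diagonal Kloosterman sums are
$$
S_\Gamma(r;c)=\sum_{\substack{a\bmod c,\ (a,c)=1\\a\equiv\pm1\,(d)}}e\Bigl(\frac{r(a+\bar a)}c\Bigr).
$$
Let
$$
u_j(z)=y^{1/2}\sum_{n\ne0}\rho_j(n)K_{it_j}(2\pi|n|y)e(nx)
$$
run over an orthonormal basis of Maass cusp forms for $\Gamma$. Kim and Sarnak \cite{KS} proved that $\theta_j:=|\mathrm{Im}\,t_j|\le\theta$. In what follows $\sum_j$ also includes the corresponding integrals over the Eisenstein spectrum, where $\theta_j=0$.

\begin{lemma}[{\cite[Theorem~2]{DI}}]\label{ls}
For $\Gamma=\Gamma_0(q)$, $T\ge1$ and $K\ge1/2$,
$$
\sum_{|t_j|\le T}\frac1{\cosh\pi t_j}\Bigl|\sum_{K<k\le2K}b_k\rho_j(\pm k)\Bigr|^2\ll\Bigl(T^2+\frac{K^{1+\varepsilon}}q\Bigr)\|b\|_2^2.
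$$
The same bound holds for the holomorphic forms of weight at most $T$, normalized as in the Kuznetsov formula.
\end{lemma}

\begin{lemma}\label{nt}
Let $a\le X^{1/2}$ be $1$ or a prime not dividing $h$. Then
$$
\sum_{\substack{X/2<an\le X\\P^-(n)\ge X^{1/4}}}|\lambda_g(an+h)|\ll\frac X{aL^2}\prod_{p\le X}\Bigl(1+\frac{|\lambda_g(p)|}p\Bigr).
$$
\end{lemma}

This is the Nair--Tenenbaum bound \cite{NT}, in Henriot's form \cite{He}, for the primitive polynomial $n(an+h)$. Its discriminant $h^2$ does not depend on $a$, and its coefficients are at most a fixed power of the length of the sum.

\section{Application of combinatorial identities}

The theorems will follow from three estimates.

\begin{proposition}\label{p1}
Let $Z\ge1$, and let $W$ be real, smooth and supported in $[1/2,1]$, with $W^{(j)}\ll_jZ^j$. There is a constant $B$ such that for $q\le X^{1/2}$,
$$
\sum_n\lambda_f(n)\lambda_g(qn+h)W\Bigl(\frac{qn}X\Bigr)\ll Z^B\tau(q)L\,X^{3/4}q^{-1/2}.
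$$
\end{proposition}

\begin{proposition}\label{p2}
Let $X^{9/10}\le MN\ll X$, with $M\ge1$ and $M^2\ll N$. Let $\alpha_m\ll\tau(m)^C$ and $\beta_n\ll\tau(n)^C$ be supported on $m\asymp M$ and $n\asymp N$. Then
$$
\sum_{m,n}\alpha_m\beta_n\lambda_g(mn+h)\ll\mathcal L\,MN\Bigl(M^{-1/2}+(M^2/N)^{\frac14-\frac\vartheta2}\Bigr)
$$
holds both with $(\vartheta,\mathcal L)=(1/4,L^{O_C(1)})$ and with $(\vartheta,\mathcal L)=(\theta,X^\varepsilon)$.
\end{proposition}

\begin{proposition}\label{p3}
Let $X^{9/10}\le X_0\ll X$, $1\le Z\le X^{1/10}$, $A\ge1$ and $qA^2\ll X_0$. Let $U$ be smooth and supported in $[1/2,2]$, with $U^{(j)}\ll_j1$. Let $w$ be smooth and supported on $x\asymp X_0$, with $w^{(j)}\ll_j(Z/X_0)^j$ and $\int|w'|\ll1$. Then
$$
\sum_aU\Bigl(\frac aA\Bigr)\sum_{n\equiv h\,(qa)}\lambda_g(n)w(n)\ll X^{1/2+\varepsilon}\Bigl(Z+Z^{1/2}(X/q^2)^\theta\Bigr).
$$
\end{proposition}

For a given $\varepsilon$ each proof uses finitely many derivatives. So inserting a factor $x^{iv}$ in a weight costs at most a fixed power of $1+|v|$. This is harmless under the Mellin integral of a function with bounded derivatives.

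\begin{proof}[Proof of Theorem~\ref{t1}]
It suffices to treat $X/2<p\le X$. Take $W$ as in Proposition~\ref{p1} with $Z=L^{10}$, equal to $1$ on $[1/2+1/Z,1-1/Z]$. Inserting $W(p/X)$ changes the sum by $O(XL^{-9})$. For a large constant $A$ put
$$
Y=L^A,\qquad z=X^{1/3}Y^{-2},\qquad P=X^{1/2}Y^{-2}.
$$
Let $\lambda^\flat(n)=\lambda_f(n)$ if $n$ has no prime factor below $z$, and $\lambda^\flat(n)=0$ otherwise. We claim that for any coefficients $|\gamma_k|\le2$,
\begin{equation}\label{sifted}
\sum_{k\le P}\gamma_k\sum_n\lambda^\flat(n)\lambda_g(kn+h)W\Bigl(\frac{kn}X\Bigr)\ll XL^{-9}.
\end{equation}

We have $\lambda^\flat(n)=\sum_{d\ell=n}\nu(d)\lambda_f(\ell)$, where
$$
\sum_d\nu(d)d^{-s}=\prod_{p<z}\bigl(1-\lambda_f(p)p^{-s}+p^{-2s}\bigr),\qquad|\nu(d)|\le\tau(d).
$$
For $d\le Y$ we apply Proposition~\ref{p1} with $q=kd\le X^{1/2}/Y$. These terms contribute $XL^{O(1)}Y^{-1/2}$. The terms in which $d$ is divisible by a prime square $p^2>z$ contribute $O(X^{1+\varepsilon}z^{-1/2})$.

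Every other $d$ with $\nu(d)\neq0$ exceeds $Y$ and is a product of coprime prime powers, each at most $z$. Arrange them by increasing prime, and let $m$ be the shortest initial product exceeding $Y$. Then
$$
d=md',\qquad Y<m\le X^{1/3}/Y,\qquad P^+(m)<P^-(d'),\qquad\nu(d)=\nu(m)\nu(d'),
$$
where we read $P^-(1)$ as $[X]$. The only condition joining $m$ to $d'$ is $P^+(m)<P^-(d')$. We remove it with the identity
$$
\mathbf 1_{u<v}=\int_0^1e((v-u)t)\sum_{1\le j\le X}e(-jt)\,dt\qquad(1\le u,v\le X),
$$
whose kernel has $L^1$-norm $O(L)$. Mellin inversion separates the variables in $W$ at a cost of $O(Z^2)$. Now group $kd'\ell$ into one variable and split $m$ into dyadic ranges. Proposition~\ref{p2} with $\vartheta=1/4$ bounds the total by $XL^{O(1)}Y^{-3/8}$. The exponents $O(1)$ are independent of $A$, so \eqref{sifted} follows once $A$ is large.

For $X/2<n\le X$ set
$$
R(n)=\lambda^\flat(n)-\sum_{\substack{pn'=n\\z\le p\le P}}\lambda_f(p)\lambda^\flat(n').
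$$
By \eqref{sifted}, $\sum_nR(n)\lambda_g(n+h)W(n/X)\ll XL^{-9}$. The function $R$ is bounded and supported on products of at most three primes, each at least $z$. It equals $\lambda_f$ at primes. It vanishes at $n=p_1p_2$ if $p_1\le P$, since then $p_2>P$. Hence each composite $n$ in its support has a prime factor in
$$
\mathcal I=[z,X^{1/3}]\cup(P,X^{1/2}].
$$
By Lemma~\ref{nt} the composite $n$ contribute
$$
\ll\frac X{L^2}\prod_{p\le X}\Bigl(1+\frac{|\lambda_g(p)|}p\Bigr)\sum_{p\in\mathcal I}\frac1p.
$$
The last sum is $O(\log L/L)$ by Mertens' theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Put $\delta=25/512$ and $Z=X^\delta$. Let $F$ be smooth and decreasing, equal to $1$ on $[0,1]$ and to $0$ beyond $1+1/Z$, with $F^{(j)}\ll_jZ^j$. By partial summation and Deligne's bound it suffices to estimate
$$
\sum_nb(n)\lambda_g(n+h)F(n/X),\qquad b\in\{\Lambda,\mu,\tau_k\}.
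$$
Let $\mu_0$ be the restriction of $\mu$ to $n\le(2X)^{1/4}$. On $n\le2X$, Heath-Brown's identity \cite{HB} reads
$$
\mu=\sum_{j=1}^4(-1)^{j-1}\binom4j\mu_0^{*j}*1^{*(j-1)},\qquad\Lambda=\mu*\log.
$$
We also have $\tau_k=1^{*k}$. Apply a smooth dyadic partition to each variable. This leaves $L^{O(1)}$ sums over boundedly many variables $n_i\in[N_i/2,2N_i]$, with $N_i\ge1$. By the trivial bound we may assume $X^{1-\delta}\le\prod N_i\ll X$.

Fix a large constant $C_0$, and call $n_i$ long if $N_i>C_0X^{1/4}$. There are at most three long variables, and they carry smooth weights.

Suppose first that some subproduct $M$ of the $N_i$ lies in $[X^{2\delta},C_0X^{1/4}]$. We separate the variables in $F$ by Mellin inversion on $\mathrm{Re}\,s=1/L$, at a cost of $O(L)$. Since $\frac14-\frac\theta2=\frac{25}{128}$, Proposition~\ref{p2} gives the bound
$$
X^{1+\varepsilon}\bigl(X^{-\delta}+(X^{-1/4})^{25/128}\bigr)\ll X^{1-\delta+\varepsilon}.
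$$

Otherwise each variable that is not long has $N_i<X^{2\delta}$. As $4\delta<1/4$, the product $D$ of these $N_i$ is also less than $X^{2\delta}$. So there is at least one long variable. Let $a\asymp A$ and $a'\asymp A'$, with $A\le A'$, be the two longest long variables. If there is only one, call it $a'$ and introduce a dummy variable $a=1$ with $A=1$. The product $q$ of the other variables satisfies
$$
q\ll D(X/D)^{1/3}\le Q:=X^{51/128}.
$$
Fix $q$, and put $X_0=qAA'$ and $n=qaa'+h$. The weight of $a'$ is a smooth function of $\frac{n-h}{X_0}\cdot\frac Aa$. Insert the redundant factor $U_0((n-h)/X_0)$ and separate $n$ from $a$ by Mellin inversion. Then Proposition~\ref{p3} applies. Summing over $q$ we get
$$
X^\varepsilon\bigl(QX^{1/2}Z+Q^{1-2\theta}X^{1/2+\theta}Z^{1/2}\bigr)=X^\varepsilon\bigl(X^{485/512}+X^{3871/4096}\bigr).
$$
Both exponents are less than $1-\delta=487/512$.
\end{proof}

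\section{Voronoi summation}

We will prove the following bound in Section~\ref{last}.

\begin{lemma}\label{kuz}
Let $H\ge1$, $K\ge1/2$ and $0<u_0\le1/8$. Let $\psi$ be smooth and supported in $[u_0/8,8u_0]$, with $\psi^{(j)}\ll_j(H/u_0)^j$. Then
\begin{multline*}
\sum_{K<k\le2K}b_k\sum_{c\equiv0\,(q)}\frac{S(h,k;c)}c\,\psi\Bigl(\frac{4\pi\sqrt{|h|k}}c\Bigr)\\
\ll\Bigl(\frac{qKH}{u_0}\Bigr)^\varepsilon\|b\|_2\Bigl(H^2+\frac Kq\Bigr)^{1/2}\bigl(H^{1/2}+(qu_0)^{-2\theta}\bigr).
\end{multline*}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p3}]
Apply Lemma~\ref{vor} with $c=qa$, and write $qa=d\ell$. For fixed $\ell$ the variable $d$ runs over the multiples of $q_\ell=q/(q,\ell)$. With $D=qA/\ell$, our sum becomes
$$
2\pi i^\kappa\sum_{\ell\le2qA}\frac1\ell\sum_{d\equiv0\,(q_\ell)}\frac{U(d/D)}{d^2}\sum_k\lambda_g(k)S(h,k;d)\int w(x)J_{\kappa-1}(\beta\sqrt x)\,dx,
$$
where $\beta=4\pi\sqrt k/d$. Integration by parts gives
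$$
\int w(x)J_{\kappa-1}(\beta\sqrt x)\,dx=-\frac2\beta\int\bigl(w(x)x^{-(\kappa-1)/2}\bigr)'x^{\kappa/2}J_\kappa(\beta\sqrt x)\,dx.
$$
After $j$ such steps the integral is seen to be $O_j(X_0(Z/\beta\sqrt{X_0})^j)$. So we need only consider the dyadic ranges $K<k\le2K$ with
$$
Y:=\sqrt{KX_0}/D\le ZX^\varepsilon.
$$
In these ranges we integrate by parts once. The function multiplying $J_\kappa$ has $L^1$-norm $O(X_0^{1/2})$, because $\int|w'|\ll1$. Thus, up to a negligible error, our sum is
\begin{equation}\label{red}
\ll X^{1/2+\varepsilon}\sum_{\ell\le2qA}\frac1\ell\sup_{K,\ x\asymp X_0}|\mathcal T|,
\end{equation}
where
$$
\mathcal T=\sum_{K<k\le2K}\frac{\lambda_g(k)}{\sqrt k}\sum_{d\equiv0\,(q_\ell)}\frac{S(h,k;d)}dU\Bigl(\frac dD\Bigr)J_\kappa\Bigl(\frac{4\pi\sqrt{kx}}d\Bigr).
$$

Put $u=4\pi\sqrt{|h|k}/d$ and $u_0=4\pi\sqrt{|h|K}/D\asymp YX_0^{-1/2}$. Then $d/D=(k/K)^{1/2}u_0/u$, and $U_0(u/u_0)=1$ on the support of the sum. Mellin inversion of $U$ brings $\mathcal T$ to the shape of Lemma~\ref{kuz}, with
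$$
b_k=\frac{\lambda_g(k)}{\sqrt k}\Bigl(\frac kK\Bigr)^{-iv/2},\qquad\psi(u)=U_0\Bigl(\frac u{u_0}\Bigr)\Bigl(\frac u{u_0}\Bigr)^{iv}J_\kappa\bigl(u\sqrt{x/|h|}\bigr).
$$
The argument of $J_\kappa$ has size $Y$. So, up to powers of $1+|v|$,
$$
\psi^{(j)}\ll_j\min(Y,Y^{-1/2})\bigl((1+Y)/u_0\bigr)^j.
$$
Moreover $\|b\|_2\ll X^\varepsilon$, and $K/q_\ell\ll Y^2$ because $qA^2\ll X_0$. Lemma~\ref{kuz} gives
\begin{align*}
\mathcal T&\ll X^\varepsilon\min(Y,Y^{-1/2})(1+Y)\Bigl((1+Y)^{1/2}+\Bigl(\frac{X_0}{q_\ell^2Y^2}\Bigr)^\theta\Bigr)\\
&\ll X^\varepsilon(q,\ell)\bigl(Z+Z^{1/2}(X/q^2)^\theta\bigr).
\end{align*}
We insert this in \eqref{red} and use $\sum_{\ell\le2qA}(q,\ell)/\ell\ll X^\varepsilon$.
\end{proof}

\section{Cauchy inequality and unfolding}

We need two more estimates from Section~\ref{last}.

\begin{lemma}\label{den}
Let $\Gamma=\Gamma_{q,d}$, $r\ne0$ and $C,V\ge1$. Then
\begin{equation}\label{weil}
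\sum_{\substack{c\le C\\q|c}}\frac{|S_\Gamma(r;c)|}c\ll\tau(q)\tau(|r|)(r,q)^{1/2}\frac{C^{1/2}\log2C}q.
\end{equation}
If $|r|\ll q$, then also
\begin{equation}\label{dens}
\sum_j\frac{|\rho_j(r)|^2V^{2\theta_j}}{(1+|t_j|)^8\cosh\pi t_j}\ll(qV)^\varepsilon(r,q)^{1/2}\Bigl(1+\frac{|r|V}{q^2}\Bigr)^{2\theta}.
\end{equation}
\end{lemma}

For a function $\Phi$ on $\Gamma\backslash G$ write
$$
\widehat\Phi(r,y)=\int_0^1\Phi(n(x)a(y))e(-rx)\,dx.
$$

\begin{lemma}\label{horo}
Let $\Phi$ be a smooth function on $\Gamma_{q,d}\backslash G$ whose derivatives of orders $0$ to $4$ are $O(1)$. Let $0<|r|\ll q$ and $2\pi|r|y\le1$. Then
$$
\widehat\Phi(r,y)\ll\mathcal E\,(r,q)^{1/4}(dqy)^{1/2}\Bigl(1+\frac1{q^2y}\Bigr)^\vartheta
$$
with $\vartheta=1/4$ and $\mathcal E=\tau(q)\tau(|r|)\log(1/y)$. If $\Phi$ is right $SO(2)$-invariant, we may also take $\vartheta=\theta$ and $\mathcal E=(q/y)^\varepsilon$.
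\end{lemma}

\begin{proof}
We work on $G/\{\pm1\}$, with the measure $v^{-2}dx\,dv\,dt$ at $n(x)a(v)k(t)$. Put
$$
I(v,t)=\int_0^1\Phi(n(x)a(v)k(t))e(-rx)\,dx.
$$
Choose $\eta(v,t)$ supported on $y\le v\le2y$, with $|\eta|\le1$ and $\eta I=|I|$ there. Define
$$
\Psi(n(x)a(v)k(t))=e(-rx)\eta(v,t),\qquad\mathcal P(\xi)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Psi(\gamma\xi).
$$
Unfolding and Cauchy's inequality give
$$
\int_0^\pi\!\!\int_y^{2y}|I(v,t)|\frac{dv\,dt}{v^2}=\int_{\Gamma\backslash G}\Phi\mathcal P\ll(dq\tau(q))^{1/2}\|\mathcal P\|_2.
$$
Let $w_c=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. A second unfolding and the Bruhat decomposition give
$$
\|\mathcal P\|_2^2=\int_{\Gamma_\infty\backslash G}|\Psi|^2+\sum_{q|c}S_\Gamma(-r;c)\int_{G/\{\pm1\}}\overline{\Psi(\xi)}\Psi(w_c\xi)\,d\xi.
$$
The first integral is $O(1/y)$. On the support of the second, both $v$ and $v/(c^2(x^2+v^2))$ lie in $[y,2y]$, so that $x^2+v^2\le2/c^2$. This integral therefore vanishes for $c>2/y$, and is $O(1/(cy))$ otherwise. Hence
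\begin{equation}\label{l1}
\int_0^\pi\!\!\int_y^{2y}|I(v,t)|\frac{dv\,dt}v\ll(dq\tau(q)y)^{1/2}\Bigl(1+\sum_{\substack{c\le2/y\\q|c}}\frac{|S_\Gamma(r;c)|}c\Bigr)^{1/2}.
\end{equation}
By the fundamental theorem of calculus in each variable,
$$
|I(y,0)|\ll\sum_{i,j\in\{0,1\}}\int_0^\pi\!\!\int_y^{2y}\bigl|(v\partial_v)^i\partial_t^jI(v,t)\bigr|\frac{dv\,dt}v.
$$
Each $(v\partial_v)^i\partial_t^jI$ is a linear combination, with bounded coefficients depending on $t$, of the functions $I$ attached to derivatives of $\Phi$ of order at most two. So \eqref{l1} applies to each term, and \eqref{weil} gives the first assertion.

For the second we regard $\Phi$ as a function on the upper half plane. Its spectral expansion \cite[Theorem~7.3]{I} gives
$$
\widehat\Phi(r,y)=y^{1/2}\sum_j\langle\Phi,u_j\rangle\rho_j(r)K_{it_j}(1/V),\qquad V=\frac1{2\pi|r|y}\ge1.
$$
The residual spectrum consists of the constants and contributes nothing. Parseval's identity for $(1+\Delta)^2\Phi$, with $\Delta$ the positive Laplacian, shows that
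$$
\sum_j(1+|t_j|)^8|\langle\Phi,u_j\rangle|^2\ll dq\tau(q).
$$
The power series of the Bessel function gives $|K_{it_j}(1/V)|^2\ll V^{2\theta_j}(\log2V)^2/\cosh\pi t_j$. Now apply Cauchy's inequality and \eqref{dens}.
\end{proof}

\section{Proof of Propositions \ref{p1} and \ref{p2}}

For Proposition~\ref{p1} take
$$
\Phi(\xi)=\phi_{g,U_0}(\xi)\,\overline{\phi_{f,W}(a(q)\xi)}.
$$
This is left invariant under $\Gamma_0(q)$. By Lemma~\ref{kir} its derivatives of order at most four are $O(Z^B)$, uniformly in $q$. Also
$$
\widehat\Phi(h,1/X)=\frac{q^{1/2}}X\sum_n\lambda_f(n)\lambda_g(qn+h)W\Bigl(\frac{qn}X\Bigr).
$$
The first part of Lemma~\ref{horo}, with $d=1$, gives the proposition.

We turn to Proposition~\ref{p2}, and call the bilinear sum $\mathcal B$. Put $\omega(t)=t^{(\kappa-1)/2}e^{-2\pi t}$ for $t>0$, and $\omega(t)=0$ otherwise. Then
$$
\tilde g(z):=y^{\kappa/2}g(z)=y^{1/2}\sum_{u\ge1}\lambda_g(u)\omega(uy)e(ux).
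$$
For $m\asymp M$ and $n\asymp N$ we have $\omega(n/N)\asymp1$ and
$$
\omega\Bigl(\frac{mn+h}{mN}\Bigr)=\omega\Bigl(\frac nN\Bigr)\Bigl(1+O\Bigl(\frac1{MN}\Bigr)\Bigr).
$$
We insert the ratio of these two weights in $\mathcal B$, with an error $L^{O(1)}$. Cauchy's inequality in $n$ then gives
\begin{equation}\label{cs}
|\mathcal B|^2\ll L^{O(1)}\Bigl(1+N\sum_{m,m'}|\alpha_m\alpha_{m'}\mathcal G(m,m')|\Bigr),
\end{equation}
where
$$
\mathcal G(m,m')=\sum_{n\in\mathbb Z}\lambda_g(mn+h)\lambda_g(m'n+h)\,\omega\Bigl(\frac{mn+h}{mN}\Bigr)\omega\Bigl(\frac{m'n+h}{m'N}\Bigr).
$$
The terms $m=m'$ of the double sum total $O(MNL^{O(1)})$. To see this, group them by the value of $mn$ and use the mean values of powers of $\tau$.

For $m\ne m'$ write $m=dm_1$ and $m'=dm_2$ with $(m_1,m_2)=1$. Choose integers with $s_1m_1+s_2m_2=1$, and put
$$
q=mm',\qquad r=h(m_2-m_1),\qquad y=\frac d{qN}.
$$
The integer solutions of $m_2u-m_1u'=r$ are $u=h+m_1t$, $u'=h+m_2t$ with $t\in\mathbb Z$, and here $t=s_1(u-h)+s_2(u'-h)$. Those occurring in $\mathcal G(m,m')$ are the ones with $d|t$. Detecting this by additive characters, we obtain
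$$
\mathcal G(m,m')=\frac{q^{1/2}N}d\sum_{j\bmod d}e\Bigl(-\frac{jh(s_1+s_2)}d\Bigr)\widehat{\Phi_j}(r,y),
$$
where
$$
\Phi_j(z)=\tilde g\Bigl(m_2z+\frac{js_1}d\Bigr)\,\overline{\tilde g\Bigl(m_1z-\frac{js_2}d\Bigr)}.
$$

The function $\Phi_j$ is invariant under $\Gamma_{q,d}$. Indeed, let $x\in d^{-1}\mathbb Z$ and $c'=c/m_i$. Then
$$
\begin{pmatrix}m_i&x\\0&1\end{pmatrix}\begin{pmatrix}a&b\\c&a'\end{pmatrix}\begin{pmatrix}m_i&x\\0&1\end{pmatrix}^{-1}=\begin{pmatrix}a+xc'&m_ib+x(a'-a)-x^2c'\\c'&a'-xc'\end{pmatrix}.
$$
For a matrix in $\Gamma_{q,d}$ we have $d^2|c'$ and $a\equiv a'\pmod d$, so the right side is integral. The two factors of automorphy agree and have modulus one, so they cancel. On $G$, the function $\Phi_j$ is a product of left translates of the lift of $g$ and of its conjugate. Its derivatives are therefore bounded independently of all the parameters.

We have $dqy=d^2/N$, $1+1/(q^2y)\ll N/M^2$ and $(r,q)\le|h|(m_2-m_1,d^2)$. Both parts of Lemma~\ref{horo} apply, and they give
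$$
\mathcal G(m,m')\ll\mathcal E\,(m_2-m_1,d^2)^{1/4}\,d\,N(M^2/N)^{\frac12-\vartheta}.
$$
For fixed $d$,
$$
\sum_{\substack{m_1,m_2\ll M/d\\m_1\ne m_2}}(m_2-m_1,d^2)\ll\tau(d^2)(M/d)^2.
$$
By H\"older's inequality, the divisor functions in $\alpha_m$, $\alpha_{m'}$ and $\mathcal E$ cost a further factor $(\tau(d)L)^{O(1)}$. The remaining sum $\sum_{d\ll M}\tau(d)^{O(1)}/d$ is $L^{O(1)}$. Hence
$$
\sum_{m\ne m'}|\alpha_m\alpha_{m'}\mathcal G(m,m')|\ll\mathcal L\,M^2N(M^2/N)^{\frac12-\vartheta}
$$
for either choice of $(\vartheta,\mathcal L)$. Together with \eqref{cs} this proves Proposition~\ref{p2}.

\section{Kloosterman sums}\label{last}

It remains to prove Lemmas~\ref{den} and \ref{kuz}. The arguments are standard (compare \cite{DI}, \cite[Chapter~16]{IK} and \cite{T2}). We give them because we need the groups $\Gamma_{q,d}$ and the dependence on $H$.

\begin{proof}[Proof of Lemma~\ref{den}]
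Detect each congruence $a\equiv\pm1\pmod d$ by additive characters. It contributes to $S_\Gamma(r;c)$ an average of sums $S(r+jc/d,r;c)$ with coefficients of modulus one. So Weil's bound gives $|S_\Gamma(r;c)|\le2\tau(c)(r,c)^{1/2}c^{1/2}$. Write $c=qc'$. Then \eqref{weil} follows from
$$
\sum_{c'\le x}\frac{\tau(c')(r,c')^{1/2}}{\sqrt{c'}}\le\sum_{b|r}\tau(b)\sum_{c''\le x/b}\frac{\tau(c'')}{\sqrt{c''}}\ll\tau(|r|)x^{1/2}\log2x\qquad(x\ge1).
$$

For $V_0\ge1$ let $\varphi(t)=(V_0^{it}+V_0^{-it})^2(1+t^2)^{-4}$. This is nonnegative on the spectrum. The Kuznetsov formula \cite[Theorem~9.3]{I} gives
$$
\sum_j\frac{|\rho_j(r)|^2\varphi(t_j)}{\cosh\pi t_j}\ll1+\sum_{q|c}\frac{|S_\Gamma(r;c)|}c\Bigl|\int_{\mathbb R}J_{2it}\Bigl(\frac{4\pi|r|}c\Bigr)\frac{t\varphi(t)}{\cosh\pi t}\,dt\Bigr|.
$$
Move the contour to $\mathrm{Im}\,t=-1/4-\varepsilon$. Poisson's integral gives $J_\nu(x)\ll x^{\mathrm{Re}\,\nu}/|\Gamma(\nu+1/2)|$ on this line, so the integral is $O((|r|V_0/c)^{1/2+2\varepsilon})$. By \eqref{weil} the right side is
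$$
\ll(qV_0)^{O(\varepsilon)}(r,q)^{1/2}\bigl(1+(|r|V_0)^{1/2}/q\bigr).
$$
The choice $V_0=1$ bounds the part of \eqref{dens} with real $t_j$. For the exceptional part take $V_0=\max(1,\min(V,q^2/|r|))$. Then $|r|V_0\ll q^2$ and
$$
V^{2\theta_j}\le(V/V_0)^{2\theta}\varphi(t_j)\le(1+|r|V/q^2)^{2\theta}\varphi(t_j).
$$
This proves \eqref{dens}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{kuz}]
Apply the Kuznetsov formula for $\Gamma_0(q)$ \cite[Theorem~1]{DI}. The Maass and Eisenstein spectra contribute
$$
\ll\sum_j\frac{|\psi^*(t_j)|}{\cosh\pi t_j}\,|\rho_j(|h|)|\,\Bigl|\sum_kb_k\rho_j(\pm k)\Bigr|.
$$
Here $\psi^*(t)$ is the integral of $\psi(u)/u$ against $(J_{2it}(u)-J_{-2it}(u))/\sinh\pi t$ if $h>0$, and against $K_{2it}(u)\cosh\pi t$ if $h<0$. On the support of $\psi$ we have $u\le1$. Insert the power series of the Bessel functions, use Stirling's formula, and integrate by parts termwise when $|t|>H$. This gives
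$$
\psi^*(t)\ll\frac{\log(1/u_0)}{(1+|t|)^{1/2}(1+|t|/H)^3}\quad(t\in\mathbb R),\qquad\psi^*(t_j)\ll u_0^{-2\theta_j}\log(1/u_0)\quad(\theta_j>0).
$$

We now omit factors $(qKH/u_0)^\varepsilon$. For real $t_j$ with $1+|t_j|\asymp T$, use Cauchy's inequality and apply Lemma~\ref{ls} to both factors. These terms contribute
$$
\ll\frac{T^{1/2}}{(1+T/H)^3}\Bigl(T^2+\frac Kq\Bigr)^{1/2}\|b\|_2.
$$
The sum over dyadic $T$ is $O(H^{1/2}(H^2+K/q)^{1/2}\|b\|_2)$. When $h>0$ the holomorphic forms also occur. In weight $\ell$ their transform is $\int J_{\ell-1}(u)\psi(u)\,du/u\ll1/(\ell-1)!$, so Lemma~\ref{ls} gives them the same bound.

For the exceptional spectrum we use Lemma~\ref{ls} on the sum over $k$, and \eqref{dens} with $V=u_0^{-2}$ on the other factor. The contribution is
$$
\ll\bigl(1+(qu_0)^{-2}\bigr)^\theta(1+K/q)^{1/2}\|b\|_2,
$$
which is also admissible.
\end{proof}

\begin{thebibliography}{BGHT}

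\bibitem[ABL]{ABL} E. Assing, V. Blomer and J. Li, \emph{Uniform Titchmarsh divisor problems}, Adv. Math. 393 (2021); arXiv:2005.13915.

\bibitem[BGHT]{BGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).

\bibitem[BH]{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008).

\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).

\bibitem[DFI]{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982).

\bibitem[He]{He} K. Henriot, \emph{Nair--Tenenbaum bounds uniform with respect to the discriminant}, Math. Proc. Cambridge Philos. Soc. 152 (2012); erratum, 157 (2014).

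\bibitem[I]{I} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[JL]{JL} Y. Jiang and G. L\"u, \emph{The Bombieri--Vinogradov theorem on higher rank groups and its applications}, Canad. J. Math. 72 (2020).

\bibitem[KN]{KN} J. Kim and K. Nath, \emph{On binary correlations of Fourier coefficients of holomorphic cusp forms at prime arguments}, arXiv:2511.10594.

\bibitem[KS]{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003).

\bibitem[Li]{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.

\bibitem[LWW]{LWW} G. L\"u, Z. Wang and J. Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242.

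\bibitem[M]{M} R. Munshi, \emph{Shifted convolution of divisor function $d_3$ and Ramanujan $\tau$ function}, arXiv:1304.0377.

\bibitem[NT]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).

\bibitem[O]{O} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 2026.

\bibitem[P]{P} N. J. E. Pitt, \emph{On an analogue of Titchmarsh's divisor problem for holomorphic cusp forms}, J. Amer. Math. Soc. 26 (2013).

\bibitem[S]{S} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

\bibitem[T1]{T1} B. Topacogullari, \emph{The shifted convolution of divisor functions}, Q. J. Math. 67 (2016).

\bibitem[T2]{T2} B. Topacogullari, \emph{The shifted convolution of generalized divisor functions}, Int. Math. Res. Not. (2018).

\bibitem[TC]{TC} \emph{Two-point Chowla and multiplicative functions at shifted primes}, preprint, arXiv:2612.15815.

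\end{thebibliography}

\end{document}
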